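\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\D}[1]{\widehat{#1}}
\newcommand{\LG}[1]{{}^{L}#1}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Cent}{\operatorname{Cent}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On the base change problem for reductive groups}
\author{Claude}
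\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F70 (primary); 11F72, 22E55 (secondary)}
\keywords{cyclic base change, twisted endoscopy, transfer factors, trace formula}

\begin{abstract}
Let $G$ be a connected reductive group over a number field $F$, and let $E/F$ be cyclic of prime degree $\ell$. Functoriality predicts that every automorphic representation of $G(\A_F)$ has a base change to $G(\A_E)$. For general $G$ this has been available only under local conditions on the representation. We prove it as a weak lifting, with no condition on the representation, whenever $\ell$ is good for $G$. Every prime $\ell\geq 7$ is good for every $G$. As a consequence, weak base change exists for all reductive groups along all Galois extensions of degree prime to $30$. The proof lifts the endoscopic data of $G$ to twisted endoscopic data of $\Res_{E/F}G$ and shows that the transfer factors do not change.
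\end{abstract}

\maketitle

\section{Standard notations}

Throughout, $F$ is a number field, with ad\`ele ring $\A_F$, absolute Galois group $\Gamma$ and Weil group $W_F$. For a connected reductive group $G$ over $F$, the symbols $Z_G$, $G_{der}$, $G_{ad}$, $G_{sc}$ stand for the centre, the derived group, the adjoint group and the simply connected cover of $G_{der}$. The group $\LG{G}=\D{G}\rtimes W_F$ is formed with a fixed $\Gamma$-splitting of $\D{G}$. A torus is \emph{induced} if its character group has a basis permuted by $\Gamma$. The set of everywhere locally trivial classes in $H^1$ is written $\ker^1$.

A \emph{family} for $G$ is a collection $c=(c_v)$, given for almost all places $v$, of semisimple $\D{G}$-conjugacy classes in $\D{G}\rtimes\mathrm{Frob}_v$. Families that agree almost everywhere are identified, except when a set of places has been fixed explicitly. An automorphic representation $\pi$ has a family $c(\pi)$ of Satake parameters, and such families are called \emph{automorphic}. A family is \emph{Eisenstein} if it is the image of an automorphic family for a Levi subgroup of a proper parabolic $F$-subgroup. By \cite{L2}, Eisenstein families are automorphic, and $c(\pi)$ is Eisenstein whenever $\pi$ is not cuspidal.

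\section{Introduction}

Let $G$ be a connected reductive group over $F$ and let $E$ be a finite extension of $F$. A family $c$ for $G$ determines a family $c_E$ for $G_E$ by
\[
(c_E)_w=c_v^{[E_w:F_v]},\qquad w\mid v.
\]
One of the basic cases of Langlands' principle of functoriality is the following.

\begin{conjecture}\label{conj}
If $c$ is automorphic, then so is $c_E$.
\end{conjecture}

Suppose $E/F$ is cyclic. The conjecture was proved for $GL(2)$ by Langlands \cite{L3}, after work of Saito and Shintani, and for $GL(n)$ by Arthur and Clozel \cite{AC}. For classical groups one can approach it through the transfer to $GL(n)$ \cite{A2}. For general groups the closest result is that of Labesse \cite{La1}, who constructs the lifting for representations with Steinberg components at auxiliary places. Treumann and Venkatesh \cite{TV} obtain liftings of Hecke eigenclasses modulo $\ell$ along extensions of degree $\ell$. Over function fields, B\"ockle, Feng, Harris, Khare and Thorne \cite{BFHKT} lift a cuspidal representation of a split semisimple group, subject to a technical hypothesis, along cyclic extensions of almost all prime degrees. To our knowledge, no result free of local conditions has been available over number fields for groups of type $F_4$, $E_6$, $E_7$ or $E_8$.

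Write $G_{sc}=\prod_i\Res_{K_i/F}G_i$ with $G_i$ absolutely simple. We call a prime $\ell$ \emph{good} for $G$ if, for every $i$, it is not excluded by the following table.
\[
\begin{array}{l|l}
\text{type of }G_i & \text{excluded primes}\\ \hline
\text{inner }A_n & \text{none}\\
\text{outer }A_n,\ B_n,\ C_n,\ \text{non-trialitarian }D_n & 2\\
\text{trialitarian }D_4,\ G_2,\ F_4,\ E_6,\ E_7 & 2,3\\
E_8 & 2,3,5
\end{array}
\]
A prime that is good for $G$ is good for the Levi subgroups of $G$, and remains good after extension of the base field. Our main result is the following.

\begin{theorem}\label{thm}
Let $G$ be a connected reductive group over $F$, and let $E/F$ be cyclic of prime degree $\ell$, with $\ell$ good for $G$. Let $\pi$ be an automorphic representation of $G(\A_F)$.
\begin{enumerate}
\item[(i)] There is an automorphic representation $\Pi$ of $G(\A_E)$ with $c(\Pi)=c(\pi)_E$.
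\item[(ii)] Suppose $\pi$ is cuspidal and $c(\pi)_E$ is not Eisenstein. Let $S$ be a finite set of places of $F$ that split in $E$. Then $\Pi$ can be chosen cuspidal, with $\Pi_w\cong\pi_v$ for all $v\in S$ and $w\mid v$.
\end{enumerate}
\end{theorem}

The group need not be quasisplit, and $\pi$ need not be generic, tempered or cohomological.

\begin{corollary}\label{cor}
Conjecture~\ref{conj} holds for every connected reductive group $G$ and every Galois extension $E/F$ of degree prime to $30$. It suffices that the degree be prime to $6$ if no $G_i$ has type $E_8$, and that it be odd if all $G_i$ are of classical, non-trialitarian type.
\end{corollary}

The purpose of the local conditions in \cite{La1} is to kill the endoscopic terms in the trace formula. Without such conditions these terms are present, and their signs are not known. Our way around this has a parallel in Xu's paper \cite{X}. For groups $G\subseteq\tG$ with the same derived group, Xu proceeds in three steps:
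\begin{itemize}
\item the endoscopic data of $G$ lift to twisted endoscopic data of $\tG$ (\cite{X}, Proposition 3.1);
\item the lift leaves the transfer factors unchanged (\cite{X}, Lemma 3.6);
\item hence one map of test functions is compatible with all endoscopic transfers at once (\cite{X}, Lemma 3.9).
\end{itemize}
We carry out analogous steps for the inclusion $G\subseteq\Res_{E/F}G$. The endoscopic terms of the twisted trace formula can then be reassembled into the \emph{unstabilized} trace formula of $G$, where positivity is available. We also use Xu's own inclusion. Enlarging the centre turns part of the ordinary endoscopy into endoscopy twisted by nontrivial characters, and so removes it from the trace formula. This is why primes dividing the order of $Z_{G_{sc}}$ need not be excluded.

Several other ingredients have precedents. The endoscopic data for base change are studied in \cite{La2}. Kottwitz \cite{K3} compared twisted and ordinary transfer factors for unramified local extensions. The description of endoscopic data by affine Dynkin diagrams goes back to \cite{L1}. Positivity is used to produce liftings in \cite{AC} and, with the stable twisted trace formula, by Shin \cite{S}.

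Our main external input is the stabilization of the twisted trace formula by M{\oe}glin and Waldspurger \cite{MW}, recalled as Theorem~\ref{thm:MW}. As published, it assumes the twisted weighted fundamental lemma. That lemma is proved in the recent preprint of Halleck-Dub\'e \cite{HD}, and our results depend on it in the same way as \cite{MW}. We do not prove Conjecture~\ref{conj} for the excluded primes (see Remark~\ref{rk:bad}). We also do not describe the image of the lifting, or its components at the finitely many bad places that do not split in $E$.

In Section~\ref{sec:endo} we compare the endoscopy of $G$ with that of $\Res_{E/F}G$, under a hypothesis on the centre. In Section~\ref{sec:lift} we remove this hypothesis and prove the theorem. The appendix provides the rational base points used to normalize transfer factors when $G$ is not quasisplit.

\section{Endoscopy theory for base change}\label{sec:endo}

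In this section $E/F$ is cyclic of prime degree $\ell$, the prime $\ell$ is good for $G$, and $G$ satisfies the following.

\begin{hypothesis}\label{hyp}
$G_{der}$ is simply connected, $Z_G$ is an induced torus, and $Z(\D{G})^{\Gamma}$ is connected.
\end{hypothesis}

Since $Z_G$ is connected, $\D{G}_{der}$ is simply connected and $\D{G}/\D{G}_{der}=\D{Z}_G$. By Steinberg's theorem, centralizers of semisimple elements of $\D{G}$ are connected. Moreover $G$ is a $z$-extension of $G_{ad}$, over $F$ and over $E$. So the Hasse principle for adjoint groups (\cite{PR}, Theorem 6.22) and \cite[\S4]{K1} give
\begin{equation}\label{eq:ker}
\ker^1(F,Z(\D{G}))=\ker^1(E,Z(\D{G}))=1.
\end{equation}

Let $\tG=\Res_{E/F}G_E$, and let $\theta$ be the $F$-automorphism of $\tG$ given by a generator of $\mathrm{Gal}(E/F)$. Over $\bar F$ we have $\tG=G^{\ell}$, and $\theta$ is a cyclic shift. Likewise $\D{\tG}=\D{G}^{\ell}$, and $\D{\theta}$ is a cyclic shift. An element $w\in W_F$ acts on $\D{G}^\ell$ by its componentwise action composed with a power $\D{\theta}^{k(w)}$. We write $d$ for diagonal embeddings, on either side of the duality. For a torus $T$ we write $N:\Res_{E/F}T_E\to T$ for the norm. The dual of $N$ is $d$, and the dual of $d$ is the product of the coordinates.

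The diagonal extends to an L-embedding $b:\LG{G}\to\LG{\tG}$, and
\begin{equation}\label{eq:fix}
b(\LG{G})=\Cent(\D{\theta},\LG{\tG}).
\end{equation}
Under $\tG(\A_F)=G(\A_E)$, the family $b(c)$ corresponds to $c_E$.

\subsection{Twisted endoscopic datum}

Let $(L,\vartheta)$ be $(G,\mathrm{id})$ or $(\tG,\theta)$. Following \cite[\S2.1]{KS1}, with trivial twisting character, we write an endoscopic datum as $(H,\cH,s)$. Here $s\in\D{L}\D{\vartheta}$ is semisimple, and $\cH\subseteq\LG{L}$ is a split extension of $W_F$ by $\D{H}=\Cent(s,\D{L})^0$. The element $s$ commutes with $\cH$ up to a locally trivial cocycle in $Z(\D{L})$, and $H$ is the quasisplit group determined by $\cH$. The datum is elliptic if $(Z(\D{H})^\Gamma)^0\subseteq Z(\D{L})$.

An equivalence from $(H,\cH,s)$ to $(H',\cH',s')$ is an element $g\in\D{L}$ with $g\cH g^{-1}=\cH'$ and $gsg^{-1}\in Z(\D{L})s'$. The self-equivalences of a datum induce a finite group $\Out(H)$ of outer automorphisms of $\D{H}$. Let $\mathcal{E}(G)$ and $\mathcal{E}(\tG^\theta)$ be the sets of equivalence classes of elliptic data.

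\begin{lemma}\label{lem:alcove}
Let $s\in\D{G}$ be semisimple, with $\Gamma$-stable conjugacy class. Put $\D{H}=\Cent(s,\D{G})$ and $\cH=\Cent(s,\LG{G})$. Suppose that $(Z(\D{H})^\Gamma)^0\subseteq Z(\D{G})$ for the action of $\Gamma$ through $\cH$. After conjugation and multiplication by an element of $Z(\D{G})^\Gamma$, the element $s$ lies in a finite set depending only on $G$ and $\ell$, its order is finite and prime to $\ell$, and $\cH=\D{H}\rtimes W_F$.
\end{lemma}

\begin{proof}
The image of $s$ in $\D{Z}_G$ is $\Gamma$-invariant. The group $\D{Z}_G^{\,\Gamma}$ is connected because $Z_G$ is induced, so the isogeny $Z(\D{G})\to\D{Z}_G$ maps $Z(\D{G})^\Gamma$ onto it. We may therefore assume $s\in\D{G}_{der}$. Then $s$ lies in $Z(\D{H})^\Gamma\cap\D{G}_{der}$, which is finite by assumption.

As $\D{G}_{der}$ is simply connected, $s$ is conjugate to $\exp(2\pi i x)$ for a unique point $x$ of the closed fundamental alcove. Assume $s=\exp(2\pi ix)$. The action of $\Gamma$ preserves the alcove and the conjugacy class of $s$, so it fixes $x$. Hence $\cH=\D{H}\rtimes W_F$.

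The Lie algebra of $Z(\D{H})\cap\D{G}_{der}$ is spanned by the direction of the facet containing $x$. By assumption this direction has no nonzero $\Gamma$-invariant vector. Now fix a simple factor of $\D{G}_{der}$. The component of $x$ in this factor lies in the interior of a simplex, whose vertices are permuted by the stabilizer of the factor in $\Gamma$. If they formed more than one orbit, the difference of two orbit barycentres would produce an invariant vector. So the component of $x$ is the barycentre of a single orbit of vertices. In particular there are finitely many possibilities for $x$.

If the orbit is $\{0\}$, the component of $s$ is trivial. Otherwise it consists of $k\leq3$ vertices, whose simple roots have a common coefficient $n$ in the highest root. These simple roots take the value $1/kn$ on $x$, and the other simple roots of the factor vanish on $x$. The primes dividing $kn$ are all excluded by the table in the introduction. So the image of $s$ in $\D{G}_{ad}$ has order prime to $\ell$. The $\ell$-primary part of $s$ therefore lies in $Z(\D{G})^\Gamma$, and we divide $s$ by it.
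\end{proof}

Let $(H,\cH,s)$ be an elliptic datum for $G$. By \eqref{eq:ker} we can multiply $s$ by a central element so that it commutes with $\cH$. Then $\cH=\Cent(s,\LG{G})$, because $\Cent(s,\D{G})$ is connected. From now on we normalize $s$ as in Lemma~\ref{lem:alcove}. Let $t$ be the power of $s$ with $t^\ell=s$, and put
\[
\tilde s=d(t)\,\D{\theta}.
\]

\begin{proposition}\label{prop:data}
The map $(H,\cH,s)\mapsto(H,b(\cH),\tilde s)$ induces a bijection between the finite sets $\mathcal{E}(G)$ and $\mathcal{E}(\tG^\theta)$. Corresponding data have the same group $\Out(H)$.
\end{proposition}

\begin{proof}
The elements $d(t)$ and $\D{\theta}$ commute and have coprime orders, so both are powers of $\tilde s$. By \eqref{eq:fix},
\[
\Cent(\tilde s,\LG{\tG})=b(\Cent(t,\LG{G}))=b(\cH).
\]
Hence $(H,b(\cH),\tilde s)$ is an elliptic datum for $(\tG,\theta)$.

Next we show that every elliptic datum $(H',\cH',s')$ for $(\tG,\theta)$ is equivalent to one of these. By \eqref{eq:ker} and Shapiro's lemma we may assume that $s'$ commutes with $\cH'$. Let $s\in\D{G}$ be the first coordinate of $s'^{\,\ell}$. Since $\D{\theta}$ is a cyclic shift, the conjugacy class of $s$ determines the $\D{\tG}$-conjugacy class of $s'$, and the first projection is an isomorphism
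\[
\Cent(s',\D{\tG})\longrightarrow\Cent(s,\D{G}).
\]
In particular the left side is connected, and $\cH'=\Cent(s',\LG{\tG})$.

Let $h\in\cH'$ lie above $w\in W_F$. Conjugation by $hs'^{-k(w)}$ preserves each factor of $\D{G}^\ell$. On the first factor it is conjugation by an element of $\D{G}\rtimes w$. This element commutes with $s$, and it acts on $\Cent(s,\D{G})$ as $h$ acts on $\D{H}'$. So $s$ satisfies the assumptions of Lemma~\ref{lem:alcove}. It is therefore conjugate to $zs_0$, where $z\in Z(\D{G})^\Gamma$ and $(H_0,\cH_0,s_0)$ is a normalized elliptic datum. Because $Z(\D{G})^\Gamma$ is connected, $z=z_1^\ell$ with $z_1\in Z(\D{G})^\Gamma$. Then $s'$ is conjugate to $d(z_1)\tilde s_0$, and the same conjugation takes $\cH'$ to $b(\cH_0)$.

It remains to compare equivalences between normalized data $(H,\cH,s)$ and $(H',\cH',s')$. If $g_1\in\D{G}$ is an equivalence, then $g_1tg_1^{-1}\in Z(\D{G})t'$, so $d(g_1)$ is an equivalence of the twisted data. Conversely, let $g\in\D{\tG}$ be an equivalence of the twisted data. In $\D{G}_{ad}^{\,\ell}\rtimes\langle\D{\theta}\rangle$ it conjugates $d(t)\D{\theta}$ to $d(t')\D{\theta}$. Taking $\ell$-primary parts, we see that the image of $g$ commutes with $\D{\theta}$. So $g\in Z(\D{\tG})\,d(g_1)$ for some $g_1\in\D{G}$. Modulo $Z(\D{G})$, the element $g_1$ conjugates $s$ to $s'$ and $\cH$ to $\cH'$. As $\cH$ and $\cH'$ contain $Z(\D{G})$, it is an equivalence, and it induces the same map $\D{H}\to\D{H}'$ as $g$. This proves both injectivity and the assertion about $\Out(H)$.
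\end{proof}

We fix normalized representatives for $\mathcal{E}(G)$. Since $G_{der}$ is simply connected, each admits an L-isomorphism $\xi:\LG{H}\to\cH$ (\cite{L1}, Proposition 1), which we take to be bounded on $W_F$. For the twisted datum we use $b\circ\xi$. No auxiliary $z$-extensions are then needed on either side.

\subsection{Transfer factor}

Fix a place $v$, put $E_v=E\otimes_FF_v$, and fix one of the data above. Let $T$ be a maximal $F_v$-torus of $G$. Let $\delta\in T(E_v)\subseteq\tG(F_v)$ be such that $\gamma=N\delta$ is strongly regular in $G$, and let $\gamma_H\in H(F_v)$ correspond to $\gamma$. We call $(\gamma_H,\delta)$ a \emph{toral pair}.

We use the relative transfer factors of \cite[\S4]{KS1}, corrected as in \cite{KS2}, for both $(G,\mathrm{id})$ and $(\tG,\theta)$. The comparison below is term by term, so it holds for either sign convention of \cite{KS2}.

\begin{lemma}\label{lem:factor}
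For a toral pair, $\gamma_H$ is a norm of $\delta$. For two toral pairs $(\gamma_H,\delta)$ and $(\bar\gamma_H,\bar\delta)$,
\[
\Delta_{\tG^\theta,H}(\gamma_H,\delta;\bar\gamma_H,\bar\delta)=\Delta_{G,H}(\gamma_H,N\delta;\bar\gamma_H,N\bar\delta).
\]
\end{lemma}

\begin{proof}
Let $\psi:G\to G^*$ be an inner twisting to the quasisplit form, with $\psi\sigma(\psi)^{-1}=\Int u(\sigma)$ and $u(\sigma)\in G^*_{sc}$. For $\tG$ we use the twisting $\psi\times\dots\times\psi$ to $\tG^*=\Res_{E/F}G^*_E$, the cochain $d(u(\sigma))$, and the splitting induced by that of $G^*$. This twisting commutes with $\theta$, so the element $g_\theta$ of \cite[\S1.2]{KS1} can be taken to be $1$.

Choose $g\in G^*_{sc}(\bar F_v)$ such that $\Int(g)\circ\psi$ is defined over $F_v$ on $T$, and use it to view $T$ in $G^*$. Using $d(g)$, we view $\widetilde T=\Res_{E_v/F_v}T$ in $\tG^*$. Over $\bar F_v$ it belongs to a $\theta$-stable Borel pair. We have $\widetilde T^\theta=d(T)$, and $N$ identifies the coinvariants $\widetilde T_\theta$ with $T$. Let $T_H$ be the centralizer of $\gamma_H$. The admissible embedding $T_H\to T$ that sends $\gamma_H$ to $\gamma$ is thus an admissible embedding $T_H\to\widetilde T_\theta$, and it sends $\gamma_H$ to the image of $\delta$. This gives the first assertion. We make the same choices for the second pair.

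Each root $\alpha$ of $(G,T)$ gives a $\theta$-orbit of $\ell$ mutually orthogonal roots of $\widetilde T$, with sum $\alpha\circ N$. So the restricted root system of $(\tG,\widetilde T)$ is the root system of $(G,T)$, with the same Galois action, and all restricted roots are of type $R_1$ in the sense of \cite{KS1}. The restricted root $\alpha$ comes from $H$ exactly when $\alpha^\vee(t)^\ell=\alpha^\vee(s)=1$. We may therefore use the same $a$-data and $\chi$-data for both groups.

\emph{The first term.} We have $(\tG^*_{sc})^\theta=G^*_{sc}$, with its given splitting. So both groups yield the same splitting invariant in $H^1(F_v,T_{sc})$. For $\tG$ it is paired with the image of $d(t)$ under the dual of $d:T_{sc}\to\widetilde T_{sc}$. That image is $t^\ell=s$. Hence the terms $\Delta_I$ agree.

\emph{The second and fourth terms.} The factor of $\Delta_{II}$ attached to a Galois orbit of roots not from $H$ is
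\[
\chi_\alpha\Big(\frac{(\alpha\circ N)(\delta)-1}{a_\alpha}\Big)=\chi_\alpha\Big(\frac{\alpha(\gamma)-1}{a_\alpha}\Big).
\]
The determinant of $\Ad(\delta)\circ\theta-1$ on the sum of the $\ell$ root spaces above $\alpha$ is $\pm(\alpha(\gamma)-1)$. Hence the terms $\Delta_{II}$ and $\Delta_{IV}$ agree.

\emph{The third term.} For $G$, its definition in \cite[\S4.4]{KS1} uses the tori
\[
U=(T_{sc}\times\bar T_{sc})/Z_{G_{sc}},\qquad Y=(T\times\bar T)/Z_G.
\]
The corresponding tori for $\tG$ are their restrictions of scalars $\widetilde U$ and $\widetilde Y$. The term $\Delta_{III}$ is obtained by pairing two classes
\[
(\widetilde V,\widetilde D)\in H^1(F_v,\widetilde U\xrightarrow{1-\theta}\widetilde Y),\qquad
(\widetilde A,\tilde s_U)\in H^1(W_{F_v},\D{\widetilde Y}\xrightarrow{1-\D{\theta}}\D{\widetilde U}).
\]
Write $(V,D)$ and $(A,s_U)$ for the classes attached to $G$. The four ingredients compare as follows.
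\begin{itemize}
\item $V$ is formed from the cochain $gu(\sigma)\sigma(g)^{-1}$ and its analogue for the second pair. By our choices, $\widetilde V=d(V)$.
\item $\widetilde D$ is the image of $(\delta,\bar\delta^{-1})$. It lies in $\widetilde Y(F_v)$, and $N\widetilde D=D$.
\item $\widetilde A$ is formed by comparing, for $T$ and for $\bar T$, two L-embeddings of the torus given by the $\chi$-data. One passes through $\LG{H}$, and the other through the $\D{\theta}$-fixed subgroup of $\LG{\tG}$. By \eqref{eq:fix} and our choice of $b\circ\xi$, these are the embeddings for $G$ followed by $b$. So $\widetilde A=d(A)$.
\item $\tilde s_U=d(t_U)$, where $t_U$ is formed from $t$ as $s_U$ is from $s$. So $t_U^\ell=s_U$.
\end{itemize}
It follows that $(\widetilde V,\widetilde D)$ is the product of the two hypercocycles $(d(V),1)$ and $(1,\widetilde D)$. We evaluate the pairing on each, using its functoriality and its compatibility with the long exact sequences (\cite{KS1}, A.3). The first gives the Tate--Nakayama pairing of $V$ with $t_U^\ell=s_U$. The second gives the Langlands pairing of $\widetilde D$ with $d(A)$, which is the pairing of $N\widetilde D=D$ with $A$. The same decomposition for $(G,\mathrm{id})$ gives the same two factors. Hence the terms $\Delta_{III}$ agree.
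\end{proof}

We call $H$ \emph{relevant} if at every place some maximal torus of $H$ embeds admissibly in $G$. In that case Lemma~\ref{lem:global} gives an admissible embedding $T_H\to T\subseteq G$ over $F$. Choose $\bar\delta\in T(F)$ with $\bar\gamma=\bar\delta^{\,\ell}$ strongly regular, and let $\bar\gamma_H\in T_H(F)$ correspond to $\bar\gamma$. At every place we normalize the absolute transfer factors by
\[
\Delta_{G,H}(\bar\gamma_H,\bar\gamma)=\Delta_{\tG^\theta,H}(\bar\gamma_H,\bar\delta)=1.
\]
Since the base points are rational, the products of these local factors are the canonical ad\`elic transfer factors. At almost all places they are the factors for which the fundamental lemma holds (\cite{KS1}, \S7.3; \cite{MW}, VI.3). By Lemma~\ref{lem:factor}, at every place and for every toral pair,
\begin{equation}\label{eq:factor}
\Delta_{\tG^\theta,H}(\gamma_H,\delta)=\Delta_{G,H}(\gamma_H,N\delta).
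\end{equation}

\subsection{Endoscopic transfer}

The transfers of $f\in C_c^\infty(G(F_v))$ and $\tilde f\in C_c^\infty(\tG(F_v))$ are characterized by their stable orbital integrals:
\begin{equation}\label{eq:transfer}
SO(f^H,\gamma_H)=\sum_{\gamma}\Delta_{G,H}(\gamma_H,\gamma)\,O(f,\gamma),\qquad
SO(\tilde f^H,\gamma_H)=\sum_{\delta}\Delta_{\tG^\theta,H}(\gamma_H,\delta)\,O^\theta(\tilde f,\delta).
\end{equation}
The sums run over the conjugacy classes, respectively the $\theta$-twisted conjugacy classes, that correspond to $\gamma_H$. For a toral pair the twisted centralizer of $\delta$ is $d(T)$, and we give it the measure of $T(F_v)\cong T_H(F_v)$. The conventions in the literature differ from this one by a power of $|\ell|_v$ that is independent of $T$ and $H$. Such a constant will not matter.

We say that $\tilde f$ and $f$ are \emph{associated} if there is a bijection between two sets of strongly regular classes with the following properties. The first set consists of twisted classes in $\tG(F_v)$, outside which the twisted orbital integrals of $\tilde f$ vanish. The second consists of classes in $G(F_v)$, outside which the orbital integrals of $f$ vanish. Each pair of corresponding classes has representatives $\delta\in T(E_v)$ and $\gamma=N\delta$, for some maximal torus $T$ of $G$, with $O^\theta(\tilde f,\delta)=O(f,\gamma)$.

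For associated functions, \eqref{eq:factor} shows that the sums in \eqref{eq:transfer} agree term by term. Thus
\begin{equation}\label{eq:match}
\tilde f^H=f^H\quad\text{for every relevant }H\in\mathcal{E}(G).
\end{equation}
If no maximal torus of $H$ embeds admissibly in $G$ over $F_v$, then both transfers vanish, whatever the normalization.

\begin{lemma}\label{lem:functions}
Let $v$ be any place of $F$.
\begin{enumerate}
\item[(i)] There is an open neighbourhood $\Omega_v$ of $1$ in $G(F_v)$ such that every $f\in C_c^\infty(\Omega_v)$ is associated with some $\tilde f$.
\item[(ii)] Suppose $v$ splits in $E$. For a suitable ordering of the factors of $\tG(F_v)=G(F_v)^\ell$, the functions $f_1\otimes\dots\otimes f_\ell$ and $f_1*\dots*f_\ell$ are associated.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix an embedding $G\subseteq GL(n)$. Let $\mathfrak{u}$ be the set of $X\in\mathrm{Lie}\,G(F_v)$ whose eigenvalues all have absolute value less than $r$. For small $r$, the maps $X\mapsto\exp X$ and $X\mapsto\exp\ell X$ are isomorphisms from $\mathfrak{u}$ onto open invariant neighbourhoods $\Omega'$ and $\Omega_v$ of $1$. So $\epsilon\mapsto\epsilon^\ell$ is an equivariant isomorphism $\Omega'\to\Omega_v$. Its inverse is given by a convergent power series in the matrix $\epsilon^\ell-1$.

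Consider the map
\[
\Phi:\tG(F_v)\times\Omega'\longrightarrow\tG(F_v),\qquad(x,\epsilon)\longmapsto x^{-1}\epsilon\,\theta(x).
\]
On the complement $(1-\theta)\mathrm{Lie}\,\tG$ of $\mathrm{Lie}\,G$, the automorphism $\theta$ commutes with $\Ad(\epsilon)$, and its eigenvalues are nontrivial $\ell$-th roots of unity. For small $r$ the operator $\Ad(\epsilon)\theta-1$ is therefore invertible there, and $\Phi$ is a submersion.

Suppose $x^{-1}\epsilon\,\theta(x)=\epsilon'$ with $\epsilon,\epsilon'\in\Omega'$. Multiplying the Galois conjugates of this equation gives $x^{-1}\epsilon^\ell x=\epsilon'^{\,\ell}$. The power series then gives $x^{-1}\epsilon x=\epsilon'$. Hence $\theta(x)=x$, that is, $x\in G(F_v)$. It follows that the fibres of $\Phi$ are the orbits of the action $g\cdot(x,\epsilon)=(gx,g\epsilon g^{-1})$ of $G(F_v)$.

Choose $\beta\in C_c^\infty(\tG(F_v))$ with integral $1$. Define $\tilde f$ to be zero outside the image of $\Phi$, and on that image put
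\[
\tilde f(x^{-1}\epsilon\,\theta(x))=\int_{G(F_v)}\beta(g^{-1}x)\,f(g^{-1}\epsilon^\ell g)\,dg.
\]
This is well defined and smooth on the open image of $\Phi$. Its support lies in the compact set $\Phi(\operatorname{supp}\beta\times C)$, where $C\subseteq\Omega'$ is the preimage of $\operatorname{supp}f$. So $\tilde f\in C_c^\infty(\tG(F_v))$. If $\epsilon^\ell$ is strongly regular with centralizer $T$, then $\epsilon\in T(F_v)$ and $N\epsilon=\epsilon^\ell$. Interchanging the integrals gives
\[
O^\theta(\tilde f,\epsilon)=\int_{T(F_v)\backslash G(F_v)}f(g^{-1}\epsilon^\ell g)\,dg\int_{\tG(F_v)}\beta(x)\,dx=O(f,\epsilon^\ell).
\]
By the description of the fibres, $\epsilon\mapsto\epsilon^\ell$ gives a bijection from the twisted classes meeting $\Omega'$ to the classes in $\Omega_v$. This proves (i).

(ii) Here $\gamma\mapsto(\gamma,1,\dots,1)$ gives a bijection from conjugacy classes to twisted conjugacy classes. This element lies in $T(E_v)$ when $\gamma\in T(F_v)$, and its norm is $\gamma$. The equality of orbital integrals is the usual change of variables, as in \cite[Chapter 1, \S5]{AC}.
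\end{proof}

\subsection{Trace identity}

Fix a finite set $\Sigma$ of places containing the archimedean ones. We take it so large that the following hold outside $\Sigma$: the group $G$, the extension $E/F$ and the finitely many embeddings $\xi$ are unramified; the residue characteristic is large in the sense of \cite{MW}; and our transfer factors are those of the fundamental lemma.

Again let $(L,\vartheta)$ be $(G,\mathrm{id})$ or $(\tG,\theta)$. Let $\nu$ be an infinitesimal character of $L(F\otimes\mathbb{R})$, and let $c=(c_v)_{v\notin\Sigma}$ be a family. Denote by $I^{L,\vartheta}_{disc}[\nu,c]$ the $(\nu,c)$-component of the discrete part of the $\vartheta$-twisted trace formula, viewed as a distribution on $L(F_\Sigma)$. The split component of the centre is divided out as usual, and its character is determined by $\nu$. We need two features of the explicit formula for this distribution (\cite{MW}, X.5).
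\begin{enumerate}
\item[(a)] It is a linear combination of twisted characters of automorphic representations that have infinitesimal character $\nu$ and Satake parameters $c$ outside $\Sigma$. Only finitely many of them have nonzero vectors fixed by a given compact open subgroup.
\item[(b)] If $c$ is not Eisenstein, the residual spectrum and the terms from proper Levi subgroups do not contribute. The distribution is then a positive multiple of the twisted trace on the $(\nu,c)$-part of the cuspidal spectrum.
\end{enumerate}

\begin{theorem}[\cite{MW}, X.8.1; see \cite{A1} for $\vartheta=\mathrm{id}$]\label{thm:MW}
For $\phi\in C_c^\infty(L(F_\Sigma))$,
\[
I^{L,\vartheta}_{disc}[\nu,c](\phi)=\sum_{H}\iota(L^\vartheta,H)\sum_{(\nu_H,c_H)\mapsto(\nu,c)}S^H_{disc}[\nu_H,c_H](\phi^H).
\]
Here $H$ runs over the classes of elliptic endoscopic data, and the arrow is induced by the L-embedding of the datum. The stable distribution $S^H_{disc}[\nu_H,c_H]$ depends only on the group $H$ and on $(\nu_H,c_H)$. For a given $\phi$ the sums are finite. The coefficients have the form
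\begin{equation}\label{eq:iota}
\iota(L^\vartheta,H)=C(L^\vartheta)\,\frac{|\ker^1(F,Z(\D{H}))|}{|\pi_0(Z(\D{H})^\Gamma)|\,|\Out(H)|},
\end{equation}
with $C(L^\vartheta)>0$ independent of $H$ \textup{(\cite{KS1}, \S6.4; \cite{MW}, VI.5)}.
\end{theorem}

Two comments on this statement are needed. If $F$ has real places, \cite{MW} work with a finite union of inner forms, and we apply their theorem to functions supported on the given one. Also, once the finite components of $\phi$ are fixed, every term is a finite linear combination of twisted characters at the archimedean places, by the spectral transfer of \cite[IV.3]{MW}. So the identity is not restricted to $K$-finite functions.

\begin{proposition}\label{prop:trace}
There is a constant $C>0$ with the following property. Let $\tilde f=\prod_{v\in\Sigma}\tilde f_v$ and $f=\prod_{v\in\Sigma}f_v$, with $\tilde f_v$ and $f_v$ associated for each $v$. Then for every pair $(\nu,c)$ for $\tG$,
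\begin{equation}\label{eq:main}
I^{\tG,\theta}_{disc}[\nu,c](\tilde f)=C\sum_{(\nu_G,c_G)\mapsto(\nu,c)}I^{G,\mathrm{id}}_{disc}[\nu_G,c_G](f),
\end{equation}
where the arrow is induced by $b$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:MW} to both sides. By Proposition~\ref{prop:data} the two sums over $H$ have the same index set. By the same proposition and \eqref{eq:iota}, the ratio $\iota(\tG^\theta,H)/\iota(G,H)$ is independent of $H$. The twisted datum is embedded by $b\circ\xi$. So on both sides the pairs $(\nu_H,c_H)$ that occur are exactly those sent to $(\nu,c)$ by $b\circ\xi$.

For relevant $H$ we have $\tilde f^H=f^H$ by \eqref{eq:match}. If $H$ is not relevant, the failure occurs at a place where $G$ is not quasisplit. That place lies in $\Sigma$, so both transfers vanish. The choices of measures, including those on the split components of the centres, contribute a positive constant independent of $H$.
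\end{proof}

\begin{remark}\label{rk:bad}
If $\ell$ divides the order of $s$ in $\D{G}_{ad}$, there need not be any $t\in Z(\D{H})^\Gamma$ with $t^\ell=s$. The twisted datum attached to $s$ then need not be embedded through $b$, and the terms attached to $H$ on the two sides of \eqref{eq:main} can involve different families. This is why the argument does not reach the excluded primes.
\end{remark}

\section{Lifting automorphic representations}\label{sec:lift}

\subsection{Change of group}

Now let $G$ be any connected reductive group over $F$. Choose an induced torus $Z$ containing $Z_G$, and put
\[
G'=(G\times Z)/Z_G.
\]
Then $G\subseteq G'$ have the same derived group, and $Z_{G'}=Z$. Let $Z_0$ be the induced torus whose character group is the free abelian group on the finite $\Gamma$-set $X^*(Z_{G_{sc}})$. The tautological surjection $X^*(Z_0)\to X^*(Z_{G_{sc}})$ embeds $Z_{G_{sc}}$ in $Z_0$. Put
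\[
G_0=(G_{sc}\times Z_0)/Z_{G_{sc}},\qquad G_1=G'\times_{G_{ad}}G_0.
\]
Then $G_1$ is a central extension of $G'$ by $Z_0$. The groups $G$, $G'$ and $G_1$ have the same adjoint group, and hence the same good primes.

\begin{lemma}\label{lem:hyp}
The group $G_1$ satisfies Hypothesis~\ref{hyp}.
\end{lemma}

\begin{proof}
Its centre is the induced torus $Z\times Z_0$. The map $G_{sc}\to G_1$ is injective, because its projection to $G_0$ is. So the derived group of $G_1$ is simply connected. For $D=G_1/G_{sc}$ we have an exact sequence
\[
0\longrightarrow X^*(D)\longrightarrow X^*(Z\times Z_0)\longrightarrow X^*(Z_{G_{sc}})\longrightarrow0.
\]
By the choice of $Z_0$, the last map is surjective on $\Gamma$-invariants. The middle term is a permutation module, so its $H^1$ vanishes. Hence
\[
\pi_0(Z(\D{G}_1)^\Gamma)=\pi_0(\D{D}^\Gamma)\cong H^1(\Gamma,X^*(D))=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:reduce}
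If part \textup{(ii)} of Theorem~\ref{thm} holds for $G_1$, then it holds for $G$.
\end{lemma}

\begin{proof}
Let $\pi$ and $S$ be as in (ii). By the main theorem of Labesse and Schwermer \cite{LS}, every cuspidal representation of $G(\A_F)$ occurs in the restriction of a cuspidal representation of $G'(\A_F)$. Let $\pi'$ be such a representation for $\pi$. Then $c(\pi)$ is the image of $c(\pi')$. Let $\pi_1$ be the pullback of $\pi'$ to $G_1(\A_F)$.

We use two observations over $E$. They apply equally to corresponding Levi subgroups of $G_1$, $G'$ and $G$. First, since $Z_0$ is induced, $G_1\to G'$ is surjective on rational, local and ad\`elic points. Suppose the family of an automorphic representation of $G_1(\A_E)$ comes from $\LG{G'}$. Its central character is then trivial on $Z_0(E_w)$ for almost all $w$, and hence on $Z_0(\A_E)$. So it is the pullback of an automorphic representation of $G'(\A_E)$. Secondly, restriction of automorphic forms from $G'$ to $G$ shows that the image of an automorphic family for $G'$ is automorphic for $G$.

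It follows that $c(\pi_1)_E$ is not Eisenstein, since otherwise $c(\pi)_E$ would be. So (ii) for $G_1$ applies to $\pi_1$. By the first observation it yields a cuspidal representation $\Pi'$ of $G'(\A_E)$ with $c(\Pi')=c(\pi')_E$ and $\Pi'_w\cong\pi'_v$ for $w\mid v\in S$. The restrictions to $G(\A_E)$ of the forms in $\Pi'$ span a nonzero space of cusp forms. Let $\Pi$ be an irreducible constituent of it. Then $c(\Pi)=c(\pi)_E$.

For $w\mid v\in S$, both $\Pi_w$ and $\pi_v$ are constituents of the restriction of $\pi'_v$ to $G(F_v)$. By Clifford theory (\cite{X}, \S6.1) they are conjugate under $G_{ad}(E_w)$. The elements that conjugate $\Pi_w$ to $\pi_v$ form an open set, since the image of $G(E_w)$ is open. By weak approximation for $G_{ad}$ (\cite{PR}, Theorem 7.8), one element of $G_{ad}(E)$ serves for all these $w$. Conjugating $\Pi$ by this element preserves cuspidality and does not change the family.
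\end{proof}

\subsection{Proof of Theorem~\ref{thm}}

We argue by induction on $\dim G_{ad}$. Part (i) for the proper Levi subgroups gives the following statement, for $G$ and for any group with the same adjoint group:
\begin{equation}\label{eq:eis}
\text{if $c$ is Eisenstein over $F$, then $c_E$ is Eisenstein over $E$.}
\end{equation}
The statement is empty when there are no proper Levi subgroups, which starts the induction.

If $\pi$ is not cuspidal, then $c(\pi)_E$ is Eisenstein by \eqref{eq:eis}. Whenever $c(\pi)_E$ is Eisenstein it is automorphic. In the remaining case (i) follows from (ii). So it suffices to prove (ii). By Lemmas~\ref{lem:hyp} and~\ref{lem:reduce} we may assume that $G$ satisfies Hypothesis~\ref{hyp}. After twisting by a product of powers of absolute values of rational characters, we may also assume that $\pi$ is unitary.

Enlarge $\Sigma$ so that it contains $S$ and the places where $\pi$ is ramified. Let $(\nu,c)$ be the image under $b$ of the infinitesimal character of $\pi$ and of its Satake parameters outside $\Sigma$. By assumption $c$ is not Eisenstein. By \eqref{eq:eis}, neither is any family $c_G$ that maps to $c$. So by property (b), both sides of \eqref{eq:main} involve only the cuspidal spectrum.

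For $v\in\Sigma\setminus S$, take $f_v=h_v*h_v^*$, where $h_v^*(g)=\overline{h_v(g^{-1})}$. We choose $h_v\in C_c^\infty(G(F_v))$ with $\pi_v(h_v)\neq0$, and with support so close to $1$ that $f_v\in C_c^\infty(\Omega_v)$. Then
\[
\tr\sigma_v(f_v)\geq0\ \text{ for every irreducible unitary }\sigma_v,\qquad\tr\pi_v(f_v)>0.
\]
Fix an associated function $\tilde f_v$ by Lemma~\ref{lem:functions}(i).

For $v\in S$, take $\tilde f_v=f_{v,1}\otimes\dots\otimes f_{v,\ell}$ and $f_v=f_{v,1}*\dots*f_{v,\ell}$, with arbitrary $f_{v,j}$. At the finite places in $S$ we require the $f_{v,j}$ to be bi-invariant under a fixed compact open subgroup that fixes a nonzero vector of $\pi_v$.

Only $\theta$-stable cuspidal representations $\Pi$ contribute to the left side of \eqref{eq:main}. For such $\Pi$ and $v\in S$ we have $\Pi_v\cong\tau_v^{\otimes\ell}$ for an irreducible representation $\tau_v$ of $G(F_v)$. The twisted character of $\Pi_v$ at $\tilde f_v$ is a constant multiple of $\tr\tau_v(f_v)$. Put $\tau(\Pi)=\bigotimes_{v\in S}\tau_v$ and $f_S=\prod_{v\in S}f_v$. Then \eqref{eq:main} becomes
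\begin{equation}\label{eq:final}
\sum_{\Pi}a_\Pi\,\tr\tau(\Pi)(f_S)=\sum_{\sigma}a'_\sigma\,\tr\sigma_S(f_S).
\end{equation}
Here $\Pi$ runs over cuspidal representations of $G(\A_E)$ with family $c$, and $\sigma$ runs over cuspidal representations of $G(\A_F)$. Both sums are finite by property (a), and the coefficients are independent of $f_S$.

The coefficient $a'_\sigma$ is a positive constant times $\prod_{v\in\Sigma\setminus S}\tr\sigma_v(f_v)$, the multiplicity of $\sigma$, and the dimension of its space of spherical vectors outside $\Sigma$. Hence $a'_\sigma\geq0$ for every $\sigma$, and $a'_\pi>0$. So the character of $\pi_S$ has a nonzero coefficient on the right side of \eqref{eq:final}.

The functions $f_S$ span the whole space of test functions of the chosen level; at the archimedean places this is the theorem of Dixmier and Malliavin \cite{DM}. By linear independence of characters, some $\Pi$ with $a_\Pi\neq0$ has $\tau(\Pi)\cong\pi_S$. If $S$ is empty, this simply says that the left side of \eqref{eq:final} is nonzero. The representation $\Pi$ is cuspidal, $c(\Pi)=c(\pi)_E$, and $\Pi_w\cong\pi_v$ for $w\mid v\in S$. This completes the proof.

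\subsection{Proof of Corollary~\ref{cor}}

In each case $[E:F]$ is odd, so $\mathrm{Gal}(E/F)$ is solvable by the theorem of Feit and Thompson \cite{FT}. Hence $E$ is reached from $F$ by a tower of cyclic extensions of prime degree. Each of these degrees is good for $G$, and remains good over the intermediate fields. The operation $c\mapsto c_E$ is transitive in towers, so we can apply Theorem~\ref{thm}(i) at each step.

\appendix

\section{}

We prove here the existence of the rational base points used after Lemma~\ref{lem:factor}. The assumptions are those of Section~\ref{sec:endo}. For quasisplit $G$ the result is immediate, since every maximal torus of $H$ then embeds admissibly in $G$.

\begin{lemma}\label{lem:global}
If $H\in\mathcal{E}(G)$ is relevant, then some maximal $F$-torus of $H$ embeds admissibly in $G$ over $F$.
\end{lemma}

\begin{proof}
We use the following local-global principle (\cite{K2}, Lemma 14.1). Suppose a maximal torus of the quasisplit inner form of a group over a number field transfers to that group at every place, and is elliptic at one place. Then it transfers globally.

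Let $S_0$ be a finite set of places outside which $G$ is quasisplit. Write $G_{sc}=\prod_i\Res_{K_i/F}G_i$. In the proof of Lemma~\ref{lem:alcove}, the factor $G_i$ determines an orbit of at most three vertices under the Galois group of $K_i$. Some element of that group permutes the orbit cyclically. By the Chebotarev density theorem there is a finite place $u_i$ of $K_i$ whose decomposition group is transitive on the orbit. We can choose the $u_i$ above distinct places $v_i\notin S_0$ of $F$.

By weak approximation for maximal tori (\cite{PR}, \S7.1), there is a maximal $F$-torus $T_H$ of $H$ that embeds admissibly in $G$ at each place of $S_0$ and is elliptic in $H$ at each $v_i$. Embed $T_H$ admissibly over $F$ in the quasisplit form $G^*$, with image $T^*$. Then $T^*$ transfers to $G$ at every place.

Write $T^*_{sc}=\prod_i\Res_{K_i/F}T_i$. Since $T_H$ is elliptic in $H$ at $v_i$, the cocharacters of $\D{T}_H$ fixed by the decomposition group at $v_i$ take values in $Z(\D{H})$. In the simple factor dual to $G_i$, the Lie algebra of $Z(\D{H})$ is spanned by the direction of the simplex on the orbit of vertices. This direction has no nonzero vector fixed by the decomposition group of $u_i$. Hence $T_i$ is anisotropic at $u_i$. By the local-global principle, $T_i$ transfers to $G_i$ over $K_i$ for every $i$. Therefore $T^*$ transfers to $G$ over $F$.
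\end{proof}

\begin{thebibliography}{BFHKT}

\bibitem[A1]{A1} J. Arthur, \emph{A stable trace formula III. Proof of the main theorems}, Ann. of Math. 158 (2003).

\bibitem[A2]{A2} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

\bibitem[AC]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem[BFHKT]{BFHKT} G. B\"ockle, T. Feng, M. Harris, C. Khare and J. Thorne, \emph{Cyclic base change of cuspidal automorphic representations over function fields}, Compos. Math. 160 (2024).

\bibitem[DM]{DM} J. Dixmier and P. Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978).

\bibitem[FT]{FT} W. Feit and J. Thompson, \emph{Solvability of groups of odd order}, Pacific J. Math. 13 (1963).

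\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[K1]{K1} R. Kottwitz, \emph{Stable trace formula: cuspidal tempered terms}, Duke Math. J. 51 (1984).

\bibitem[K2]{K2} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem[K3]{K3} R. Kottwitz, \emph{Comparison of two versions of twisted transfer factors}, appendix to S. Morel, \emph{On the cohomology of certain noncompact Shimura varieties}, Ann. of Math. Stud. 173, 2010.

\bibitem[KS1]{KS1} R. Kottwitz and D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).

\bibitem[KS2]{KS2} R. Kottwitz and D. Shelstad, \emph{On splitting invariants and sign conventions in endoscopic transfer}, arXiv:1201.5658.

\bibitem[La1]{La1} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

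\bibitem[La2]{La2} J.-P. Labesse, \emph{Stable twisted trace formula: elliptic terms}, J. Inst. Math. Jussieu 3 (2004).

\bibitem[LS]{LS} J.-P. Labesse and J. Schwermer, \emph{Central morphisms and cuspidal automorphic representations}, J. Number Theory 205 (2019).

\bibitem[L1]{L1} R. Langlands, \emph{Stable conjugacy: definitions and lemmas}, Canad. J. Math. 31 (1979).

\bibitem[L2]{L2} R. Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. 33, Part 1, 1979.

\bibitem[L3]{L3} R. Langlands, \emph{Base change for $GL(2)$}, Ann. of Math. Stud. 96, 1980.

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316 and 317, 2016.

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[S]{S} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essent. Number Theory 3 (2024).

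\bibitem[TV]{TV} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\bibitem[X]{X} B. Xu, \emph{On a lifting problem of L-packets}, Compos. Math. 152 (2016).

\end{thebibliography}

\end{document}
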